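\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\rmi{\mathrm{i}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\title{Global stability of Kolmogorov flow up to the\\ Meshalkin--Sinai threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations with a sinusoidal shear force, periodic across the stream with the period of the force. The laminar solution becomes linearly unstable to long waves at Reynolds number $\sqrt2$, while the range covered by the energy method shrinks to zero as the domain gets longer. We prove that $\sqrt2$ is also the threshold of global stability. Up to and including this value, every perturbation of finite energy decays, on the infinite cylinder and on tori of any length, and its energy never exceeds three times the initial one. Below it, all bounded steady states without net flux are independent of the streamwise variable. The proof uses an explicit non-quadratic Lyapunov functional.
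\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper concerns the stability of Kolmogorov flow under perturbations of arbitrary size. In viscous time units the equations are
\begin{equation}\label{ns}
\left\{
\begin{aligned}
\partial_t u+R\,u\cdot\nabla u+\nabla P&=\Delta u+(\sin y,0),\\
\operatorname{div}u&=0,
\end{aligned}
\right.
\end{equation}
with Reynolds number $R>0$, on the domain
\[
(x,y)\in\Omega=I\times\R/2\pi\Z,\qquad I=\R\quad\text{or}\quad I=\R/L\Z,\quad L=2\pi/\alpha .
\]
We refer to these two cases as the cylinder and the torus. On the torus the velocity has mean zero. For every $R$ there is the laminar steady state
\[
U=(\sin y,0).
\]

Kolmogorov proposed \eqref{ns} in his seminar of 1958--59 as a model for the transition to turbulence \cite{AMe}. The linear problem was solved by Meshalkin and Sinai \cite{MS}. For $\alpha\ge1$ there is no instability. For $\alpha<1$ the flow loses stability at a value $R_L(\alpha)$, which tends to $\sqrt2$ as $\alpha\to0$; see \cite{CDMV} for general profiles. Thus $\sqrt2$ is the critical Reynolds number of the cylinder.

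On short tori the nonlinear problem is settled as well: for $\alpha\ge1$ all solutions converge to $U$, whatever $R$ is, by results of Yudovich \cite{Yu} and Marchioro \cite{Ma}. On long domains the available information near the threshold is local. Steady states bifurcate at $R_L(\alpha)$ \cite{Yu}. The bifurcation is supercritical according to computations \cite{OS}, to a theorem for $\alpha$ near $1$ \cite{MM}, and to the long-wave expansions of Nepomnyashchy \cite{Ne} and Sivashinsky \cite{Si}. Non-decaying flows on the cylinder are studied in \cite{AMi}. None of this excludes steady or turbulent states of large amplitude below the linear threshold, which are common in shear flows.

To exclude them one needs a Lyapunov functional. The perturbation energy \cite{FM} and its combinations with the enstrophy \cite{TY} have been used for Kolmogorov flow, mainly with bottom friction. For \eqref{ns} they are monotone only if $R=O(\alpha)$, and on the cylinder for no $R>0$; see Remark~\ref{r:energy}. For other shear flows, functionals beyond the energy have been found analytically in restricted classes of perturbations \cite{KTW}, and with computer assistance at fixed periods \cite{FGC,IAF,DCG}. The latter improve on the energy threshold but do not reach a linear one. To our knowledge, global stability of $U$ on all long tori was not known for any fixed $R>0$.

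\medskip
We show that it holds all the way to $R=\sqrt2$. Our results are the following.

\paragraph{Global stability on the cylinder (Theorems \ref{t:inst}, \ref{t:cyl})}
If $R\le\sqrt2$, every solution with $u(0)-U\in L^2$ converges uniformly to $U$, and
\[
\|u(t)-U\|_{L^2}^2\le(1+R^2)\,\|u(0)-U\|_{L^2}^2\qquad(t\ge0).
\]
If $R>\sqrt2$, then $U$ is nonlinearly unstable. Hence the global and the linear threshold coincide.

\paragraph{Global stability on tori (Theorem \ref{t:tor}, Corollary \ref{c:soft})}
Let $R_G(\alpha)$ be the largest number such that $U$ is stable and attracts all solutions for every $R<R_G(\alpha)$. Then $R_G(\alpha)>\sqrt2$ for every $\alpha<1$, and
\[
2+\frac{\alpha^2}{28}\le R_G(\alpha)^2\le R_L(\alpha)^2\le 2+9\alpha^2\qquad(0<\alpha\le\tfrac12).
\]
Slightly above $\sqrt2$, the space-time mean of $|\partial_xu|^2$ is $O(R-\sqrt2)$ for all solutions, uniformly in the length.

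\paragraph{Bounded steady states (Theorem \ref{t:liou})}
For $R<\sqrt2$, every bounded steady flow on the cylinder without net flux is independent of $x$. No smallness, decay or periodicity in $x$ is assumed.

\medskip
The starting point is the global stability proof of Zhelyazov, Han-Kwan and Rademacher \cite{ZHR} for a two-fluid plasma model, which builds on \cite{HK}. They subtract from the squared $L^2$ norm a second quadratic quantity whose time derivative contains the production term. Poincar\'e inequalities then show that the difference and its dissipation remain positive. The threshold so obtained is a limit of linear thresholds on long domains.

Here the quantity to subtract is the streamwise energy of the first harmonic in $y$. In contrast to \cite{ZHR}, the nonlinearity does not conserve it, so cubic terms appear. The new step is to subtract it only as long as the local amplitude of that harmonic stays below the laminar one, and to retain the squared excess. All cubic terms then contain a factor bounded by $1$, and the threshold is not affected.

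Two questions are not answered here. On a fixed torus a window of width $O(\alpha^2)$ remains between our bound and $R_L(\alpha)$. Also, as in \cite{MS}, perturbations have the period of the force in $y$; multiples of that period are not treated.

\medskip
In \S\ref{s:set} we expand the equations in harmonics of $y$. Section~\ref{s:spec} recalls the unstable eigenvalues, and \S\ref{s:inst} deduces nonlinear instability. The main results are stated and proved in \S\ref{s:glob}. Bounded steady states are the subject of \S\ref{s:liou}.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reformulation and setting}\label{s:set}

We equip $\Omega$ with the measure $dx\,dy/2\pi$ and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$. For complex functions of $x$ alone, $\|\cdot\|$ is the norm of $L^2(I)$, $(f,g)=\Re\int_I f\bar g\,dx$, and a prime denotes $\partial_x$. The mean over $y$ is written $[f]$.

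Let $X$ be the space of divergence-free fields in $L^2(\Omega)$, with mean zero in the case of the torus. The deviation $v=u-U$ solves
\begin{equation}\label{pert}
\partial_tv=F(v):=\mathbb P\big(\Delta v-R\,(U\cdot\nabla v+v\cdot\nabla U+v\cdot\nabla v)\big),
\end{equation}
where $\mathbb P$ is the orthogonal projection onto $X$. We use the standard two-dimensional theory \cite{Te}. Each $v(0)\in X$ generates a unique global solution, which is continuous in $X$ and, for $t>0$, smooth with values in every $H^k$. If it is bounded in $X$, then $v$ and $\partial_tv$ are bounded in every $H^k$ for $t\ge1$. Moreover,
\begin{equation}\label{RO}
\frac12\frac{d}{dt}\|v\|^2=-\|\nabla v\|^2-R\langle v_1,v_2\cos y\rangle .
\end{equation}
We call $v\in X$ \emph{regular} if it is smooth and has compact support. Regular fields are dense in $X\cap H^2$.

By incompressibility $[u_1]$ is constant in $x$, hence zero. Therefore
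\begin{equation}\label{dec}
u=(-\partial_y\Psi,\;V+\partial_x\Psi),\qquad V=[u_2],\qquad \Psi=\sum_{n\ge1}\Re\big(a_n(x)e^{\rmi ny}\big).
\end{equation}
We abbreviate $a=a_1$. The laminar state is given by $V=0$, $a=1$, and $a_n=0$ for $n\ge2$. The function $w=-\operatorname{curl}u$ satisfies
\begin{equation}\label{vort}
\partial_tw+R\,u\cdot\nabla w=\Delta w+\cos y,
\end{equation}
and $w=-V'+\sum_{n\ge1}\Re(w_ne^{\rmi ny})$ with $w_n=n^2a_n-a_n''$. Setting $W=\sum_{n\ge2}\|w_n\|^2$, we have
\begin{align}
\|v\|^2&=\|V\|^2+\tfrac12\big(\|a-1\|^2+\|a'\|^2\big)+\tfrac12\sum_{n\ge2}\big(n^2\|a_n\|^2+\|a_n'\|^2\big),\label{n0}\\
\|\nabla v\|^2&=\|V'\|^2+\tfrac12\big(\|a-1\|^2+2\|a'\|^2+\|a''\|^2\big)+\tfrac12W,\label{n1}
\end{align}
as well as
\begin{equation}\label{high}
n^2\|a_n\|^2+\|a_n'\|^2\le n^{-2}\|w_n\|^2\qquad(n\ge2).
\end{equation}

Let $K=(1-\partial_x^2)^{-1}$, which is convolution on $\R$ with $\frac12e^{-|x|}$. The mean over $y$ of the second component of \eqref{ns} and the first harmonic of \eqref{vort} give
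\begin{align}
\partial_tV&=(V'-R\tau)',\qquad \tau=[u_1u_2]=-[\partial_x\Psi\,\partial_y\Psi],\label{eqV}\\
\partial_ta&=a''-(a-1)-R\,KN.\label{eqa}
\end{align}
Here $\Re(Ne^{\rmi y})$ is the first harmonic of $u\cdot\nabla w$. Collecting the interactions of the harmonics $n$ and $n+1$, we find $N=\sum_{n\ge0}N_n$, where
\begin{equation}\label{N}
\begin{aligned}
N_0&=\rmi\,(Va-Va''+V''a),\\
N_n&=\frac{\rmi}{2}\Big((n+1)\bar a_n'w_{n+1}+n\bar a_nw_{n+1}'-na_{n+1}'\bar w_n-(n+1)a_{n+1}\bar w_n'\Big),\quad n\ge1 .
\end{aligned}
\end{equation}

\begin{remark}\label{r:energy}
Take $v=(-\partial_y\phi,\partial_x\phi)$ with $\phi=\alpha^{-1}\cos\alpha x-s\sin\alpha x\sin y$. Per unit length, the right side of \eqref{RO} equals
\[
\tfrac14Rs-\tfrac12\alpha^2-\tfrac14s^2(1+\alpha^2)^2 .
\]
This is positive for suitable $s$ as soon as $R>2\sqrt2\,\alpha(1+\alpha^2)$. The enstrophy has the same production term as the energy. Hence the same fields show that no positive definite linear combination of the two is monotone unless $R=O(\alpha)$ as $\alpha\to0$.
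\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spectrum of the linearization}\label{s:spec}

This section and the next serve only to show that our thresholds are sharp. The argument is that of \cite{MS}; we include it to have an explicit constant.

\begin{lemma}\label{l:spec}
Let $0<\alpha\le\frac12$ and $R^2\ge2+9\alpha^2$. Then the linearization of \eqref{pert} on the torus has a positive eigenvalue.
\end{lemma}

\begin{proof}
For the stream function $\phi$ of $v$ and $\zeta=-\Delta\phi$, the linearized equation is $\partial_t\zeta+R\sin y\,\partial_x(\zeta-\phi)=\Delta\zeta$. Put $\lambda_n=\alpha^2+n^2$ and
\[
\phi=e^{\sigma t+\rmi\alpha x}\sum_{n\in\Z}\frac{q_n}{\lambda_n-1}e^{\rmi ny},\qquad \sigma\ge0 .
\]
The equation becomes
\[
b_nq_n+q_{n-1}-q_{n+1}=0,\qquad b_n=\frac{2\lambda_n(\sigma+\lambda_n)}{R\alpha(\lambda_n-1)} .
\]
For $n\ge1$ we have $b_n>0$, and $b_n\to\infty$. The continued fractions $t_n=1/(b_n+t_{n+1})$ therefore converge, are positive, and depend continuously on $\sigma$. Define $q_0=1$, $q_n=-t_nq_{n-1}$ and $q_{-n}=(-1)^nq_n$ for $n\ge1$. This sequence decays rapidly and satisfies the recursion for $n\neq0$. It does so for $n=0$ if $-b_0/2=t_1$.

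For large $\sigma$ we have $-b_0/2>t_1$. At $\sigma=0$, using $t_2\le1/b_2$,
\[
-\frac{b_0}{2t_1}\le\frac1{1-\alpha^2}\left(\frac{2(1+\alpha^2)^2}{R^2}+\frac{\alpha^4(3+\alpha^2)}{2(4+\alpha^2)^2}\right)<1 .
\]
Indeed, the last fraction is less than $\alpha^4/10$, and $(2+9s)(1-s-s^2/10)>2(1+s)^2$ for $0<s\le\frac14$. So there is a root $\sigma>0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonlinear instability}\label{s:inst}

\begin{theorem}\label{t:inst}
The state $v=0$ is Lyapunov unstable in $X$ on the torus under the assumptions of Lemma~\ref{l:spec}, and on the cylinder for every $R>\sqrt2$.
\end{theorem}

\begin{proof}
Let $M$ be the time-one map of the linearized equation. On the torus its spectral radius exceeds $1$ by Lemma~\ref{l:spec}. On the cylinder, choose $\alpha\le\frac12$ with $2+9\alpha^2\le R^2$, and cut off the stream function of the periodic eigenfunction on longer and longer intervals. This gives approximate eigenfunctions, so the same is true there.

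An energy estimate and Ladyzhenskaya's inequality give, for small $v(0)$,
\[
\|v(1)-Mv(0)\|^2\le C\int_0^1\|v\|_{L^4}^4\,dt\le C\|v(0)\|^4 .
\]
By \cite[Theorem 5.1.5]{He}, the origin is unstable for a continuous map of the form $Mv+O(\|v\|^2)$ on a Banach space if $M$ has spectral radius greater than $1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global nonlinear stability}\label{s:glob}

All statements of this section come first, and their proofs follow in the same order.

The dangerous part of the production in \eqref{RO} is $-\frac R2\int V\Im a\,dx$, because the dissipation controls $V'$ but not $V$. By \eqref{eqa} the same term occurs in the derivative of $\frac14\|a-1\|^2$. Following \cite{ZHR} we subtract this quantity, but we truncate it. Set
\[
m=\max(1,|a|),\qquad c=a/m,\qquad d=a-c=(m-1)c .
\]
Thus $c(x)$ is the point of the closed unit disc nearest to $a(x)$. Our Lyapunov functional is
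\begin{equation}\label{E}
\begin{aligned}
\E(v)&=\tfrac12\|v\|^2-\tfrac14\|a-1\|^2+\tfrac14\|d\|^2\\
&=\tfrac12\|V\|^2+\tfrac14\big(\|d\|^2+\|a'\|^2\big)+\tfrac14\sum_{n\ge2}\big(n^2\|a_n\|^2+\|a_n'\|^2\big).
\end{aligned}
\end{equation}
Since $|d|\le|a-1|$, it satisfies
\begin{equation}\label{Ebounds}
\|v_2\|^2\le2\E(v)\le\|v\|^2 .
\end{equation}
The function $a\mapsto|d|^2$ has the Lipschitz gradient $2d$, so $\E$ is of class $C^1$ on $X$. For $v\in X\cap H^2$ we write $\dot\E=D\E(v)F(v)$ for its derivative along the flow.

We shall also need the functions
\[
h=Kc,\qquad p=c-h=-h'',\qquad r=a-h=d+p,\qquad J=\Im(\bar h'a),
\]
and the quantity
\[
S=\|d\|^2+\|p'\|^2+\|a''\|^2 .
\]
We have $(h\pm h')(x)=\int_0^\infty e^{-s}c(x\pm s)\,ds$ and $|c|\le1$. The parallelogram law then gives
\begin{equation}\label{hb}
|h|^2+|h'|^2\le1
\end{equation}
pointwise, however large $v$ is. This bound is the purpose of the truncation, because the nonlinearity enters the balance of $\E$ only through its product with $h$.

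\begin{lemma}\label{l:id}
For regular $v$,
\begin{equation}\label{id}
-2\dot\E=2\|V'\|^2+Q+W-R\,(N,h),
\end{equation}
where $Q=(d,a-1)+2\|a'\|^2-(c',a')+\|a''\|^2$.
\end{lemma}

\begin{lemma}\label{l:N}
For regular $v$,
\begin{align}
(N_0,h)&=2(V',J),\label{N0}\\
|(N_1,h)|&\le\tfrac12\|w_2\|\,Y,\qquad Y:=\big(\|r\|^2+\|r'\|^2\big)^{1/2}+\tfrac12\|r-a''\|,\label{N1}\\
|(N_n,h)|&\le\tfrac12\Big(\frac1n+\frac1{n+1}\Big)\|w_n\|\,\|w_{n+1}\|\qquad(n\ge2).\label{Nn}
\end{align}
\end{lemma}

These terms are absorbed by means of the next inequalities of Poincar\'e type. Their constants do not depend on $I$.

\begin{lemma}\label{l:P}
For $v\in X\cap H^2$,
\begin{align}
\|mh'\|^2+S&\le Q,\label{P1}\\
Y^2\le\tfrac{13}2S,\qquad \|p\|^2&\le S.\label{P2}
\end{align}
\end{lemma}

Together, the three lemmas give the main estimate. Note that $10/7>\sqrt2$.

\begin{proposition}\label{p:main}
Let $0<R\le10/7$. For every $v\in X\cap H^2$, on the cylinder and on any torus,
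\begin{equation}\label{main}
-2\dot\E\ge\Big(1-\frac{R^2}2\Big)\|mh'\|^2+\D,
\end{equation}
where
\[
\D=2\Big\|V'-\frac R2J\Big\|^2+\frac{S}{14}+\frac{W}{140}.
\]
Moreover, with an absolute constant $C$,
\begin{equation}\label{dx}
\|\partial_xu\|^2\le C\big(\|mh'\|^2+\D\big).
\end{equation}
\end{proposition}

\begin{theorem}\label{t:cyl}
Let $I=\R$ and $0<R\le\sqrt2$. For every $v(0)\in X$,
\begin{equation}\label{amp}
\|v(t)\|^2\le(1+R^2)\|v(0)\|^2\qquad(t\ge0),
\end{equation}
and $\|v(t)\|_{L^\infty}\to0$ as $t\to\infty$. If $R<\sqrt2$, then also $\|v(t)\|\to0$.
\end{theorem}

\begin{theorem}\label{t:tor}
Consider the torus with $0<\alpha<1$, and let $R^2\le2+\alpha^2/28$. Then \eqref{amp} holds, and there are $C,\gamma>0$, depending only on $\alpha$, such that
\[
\|v(t)\|^2\le Ce^{-\gamma t}\|v(0)\|^2\qquad\text{for all }v(0)\in X,\ t\ge0 .
\]
\end{theorem}

\begin{corollary}\label{c:soft}
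There is an absolute constant $C$ such that, for $\sqrt2<R\le10/7$, every solution on every torus satisfies
\[
\limsup_{T\to\infty}\frac1{TL}\int_0^T\|\partial_xu\|^2\,dt\le C\,(R^2-2).
\]
\end{corollary}

\begin{remark}
For weak and slowly varying cross flows, \eqref{eqa} gives $a\approx1-\rmi RV$, and \eqref{eqV} formally becomes $\partial_tV\approx(1-R^2/2)V''$. The coefficient is the eddy viscosity of \cite{Ne,Si}. By \eqref{main}, its sign decides stability at all amplitudes.
\end{remark}

\begin{proof}[Proof of Lemma \ref{l:id}]
For regular $v$ the field $u\cdot\nabla u$ has compact support, and $\langle u,u\cdot\nabla u\rangle=0$. Integration by parts gives
\[
-\langle v,u\cdot\nabla u\rangle=\langle U,u\cdot\nabla u\rangle=\langle\cos y,u\cdot\nabla w\rangle=\tfrac12(N,1).
\]
Thus the derivative of $\frac12\|v\|^2$ along the flow is $-\|\nabla v\|^2+\frac R2(N,1)$. By \eqref{eqa} and $K(c-1)=h-1$, the derivative of $-\frac14\|a-1\|^2+\frac14\|d\|^2$ is
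\[
-\tfrac12(c-1,\partial_ta)=\tfrac12(c',a')+\tfrac12(c-1,a-1)+\tfrac R2(N,h-1).
\]
We add the two expressions and insert \eqref{n1}. Since $\|a-1\|^2-(c-1,a-1)=(d,a-1)$, the result is \eqref{id}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:N}]
In the term $\rmi Va\bar h$ of $N_0\bar h$ we substitute $h=c+h''$. The product $a\bar c$ is real, so $\rmi Va\bar c$ does not contribute to the real part. Hence
\begin{align*}
(N_0,h)&=\Re\int\rmi\big(V(\bar h'a-\bar ha')'+V''\bar ha\big)\,dx\\
&=-\Re\int\rmi V'\big(\bar h'a-\bar ha'+(\bar ha)'\big)\,dx=2\int V'\Im(\bar h'a)\,dx,
\end{align*}
which is \eqref{N0}.

For $n\ge1$ we move the derivatives off $w_{n+1}$ and $\bar w_n$ in \eqref{N}:
\begin{equation}\label{Nparts}
\int N_n\bar h\,dx=\frac{\rmi}2\int\Big(w_{n+1}\big(\bar h\bar a_n'-n\bar h'\bar a_n\big)+\bar w_n\big(\bar ha_{n+1}'+(n+1)\bar h'a_{n+1}\big)\Big)dx .
\end{equation}
By \eqref{hb} and the Cauchy--Schwarz inequality, for any function $f$ and any real $j$,
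\begin{equation}\label{CS}
|\bar hf'+j\bar h'f|^2\le|f'|^2+j^2|f|^2 .
\end{equation}
For $n\ge2$, this and \eqref{high} yield \eqref{Nn}.

For $n=1$ there are two cancellations in \eqref{Nparts}. First, $\bar h\bar a'-\bar h'\bar a=\bar h\bar r'-\bar h'\bar r$. Second, $\bar h(\bar ha_2'+2\bar h'a_2)=(\bar h^2a_2)'$ has integral zero, so $w_1$ may be replaced by $w_1-h=r-a''$. Now \eqref{CS} and \eqref{high} give \eqref{N1}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:P}]
Where $|a|>1$ we have $|c|=1$ and $\Re(\bar cc')=0$. Elsewhere $m=1$, and $m'=0$ almost everywhere. From $a=mc$ we therefore obtain, almost everywhere,
\[
|a'|^2=m^2|c'|^2+m'^2,\qquad \Re(\bar c'a')=m|c'|^2,
\]
and
\[
\Re\big(\bar d(a-1)\big)=(m-1)(m-\Re c)\ge|d|^2 .
\]
Since $2m^2-m\ge m^2$, it follows that
\begin{equation}\label{Q1}
Q\ge\|d\|^2+\|a''\|^2+\|mc'\|^2+2\|m'\|^2 .
\end{equation}
We expand $c'=h'+p'$ and integrate the mixed term by parts, using $h''=-p$:
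\[
\|mc'\|^2=\|mh'\|^2+\|mp'\|^2+2\|mp\|^2-4\,(m'h',mp).
\]
As $|h'|\le1$, we have $4|(m'h',mp)|\le2\|m'\|^2+2\|mp\|^2$. Thus
\[
\|mc'\|^2+2\|m'\|^2\ge\|mh'\|^2+\|p'\|^2,
\]
and \eqref{Q1} implies \eqref{P1}.

The inequalities \eqref{P2} depend only on linear relations. Put $z=-a''$, so that $p=z+r''$ and $d=r-p$. Take the Fourier transform (or series) in $x$, and let $\kappa\ge0$ be the square of the wavenumber. Then
\begin{equation}\label{rel}
\hat p=\hat z-\kappa\hat r,\qquad \hat d=(1+\kappa)\hat r-\hat z .
\end{equation}
So the spectral density $|\hat d|^2+\kappa|\hat p|^2+|\hat z|^2$ of $S$ equals
\[
\big((1+\kappa)^2+\kappa^3\big)|\hat r|^2-2(1+\kappa+\kappa^2)\Re(\hat r\bar{\hat z})+(2+\kappa)|\hat z|^2 .
\]
Consequently the density of $13S-4(\|r\|^2+\|r'\|^2)-\|r+z\|^2$ is $A_1|\hat r|^2-2A_2\Re(\hat r\bar{\hat z})+A_3|\hat z|^2$, with
\[
A_1=8+22\kappa+13\kappa^2+13\kappa^3,\qquad A_2=14+13\kappa+13\kappa^2,\qquad A_3=25+13\kappa .
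\]
This form is positive, because
\[
A_1A_3-A_2^2=4+290\kappa+78\kappa^2+156\kappa^3>0 .
\]
Hence $2Y^2\le4(\|r\|^2+\|r'\|^2)+\|r+z\|^2\le13S$. Finally, \eqref{rel} gives $(1+\kappa)\hat p=\hat z-\kappa\hat d$. Therefore $|\hat p|^2\le|\hat z|^2+|\hat d|^2$, and $\|p\|^2\le S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
The map $F$ is continuous from $X\cap H^2$ to $X$. All terms in \eqref{main} other than $\|p'\|^2$ are thus continuous on $X\cap H^2$, and this one is lower semicontinuous and has a positive coefficient. So it suffices to prove \eqref{main} for regular $v$.

By \eqref{N0} and $|J|\le m|h'|$,
\begin{equation}\label{s1}
\begin{aligned}
2\|V'\|^2-R(N_0,h)&=2\Big\|V'-\frac R2J\Big\|^2-\frac{R^2}2\|J\|^2\\
&\ge2\Big\|V'-\frac R2J\Big\|^2-\frac{R^2}2\|mh'\|^2 .
\end{aligned}
\end{equation}
For $R\le10/7$, the bounds \eqref{N1}, \eqref{Nn} and Young's inequality give
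\begin{align*}
R|(N_1,h)|&\le\tfrac57\,Y\|w_2\|\le\tfrac17Y^2+\tfrac{25}{28}\|w_2\|^2,\\
R|(N_2,h)|&\le\tfrac35\|w_2\|\|w_3\|\le\tfrac1{10}\|w_2\|^2+\tfrac9{10}\|w_3\|^2,\\
R|(N_n,h)|&\le\tfrac5{12}\|w_n\|\|w_{n+1}\|\le\tfrac1{12}\|w_n\|^2+\tfrac{25}{48}\|w_{n+1}\|^2\qquad(n\ge3).
\end{align*}
In the sum over $n$, the coefficient of $\|w_2\|^2$ is $\frac{139}{140}$, that of $\|w_3\|^2$ is $\frac{59}{60}$, and all later ones are $\frac{29}{48}$. With \eqref{P2} we get
\begin{equation}\label{s2}
R\sum_{n\ge1}|(N_n,h)|\le\tfrac{13}{14}S+\tfrac{139}{140}W .
\end{equation}
Inserting \eqref{P1}, \eqref{s1} and \eqref{s2} into \eqref{id} proves \eqref{main}.

The bound \eqref{dx} follows from
\begin{equation}\label{dx2}
\|\partial_xu\|^2\le\|V'\|^2+\tfrac12\big(\|a'\|^2+\|a''\|^2+W\big),
\end{equation}
together with $\|V'\|\le\|V'-\frac R2J\|+\|mh'\|$, $\|a'\|\le\|h'\|+Y$ and \eqref{P2}.
\end{proof}

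\begin{proof}[Proof of Theorem \ref{t:cyl}]
By Proposition~\ref{p:main}, $\E$ is nonincreasing along the solution and
\begin{equation}\label{int}
\int_0^\infty\Big(\big(1-\tfrac{R^2}2\big)\|mh'\|^2+\D\Big)dt\le\|v(0)\|^2 .
\end{equation}
Since $[v_1]=0$, we have $\|v_1\|\le\|\nabla v\|$. Hence \eqref{RO} implies
\begin{equation}\label{ode}
\frac d{dt}\|v\|^2\le-\|v_1\|^2+R^2\|v_2\|^2=-\|v\|^2+(1+R^2)\|v_2\|^2 .
\end{equation}
By \eqref{Ebounds}, $\|v_2(t)\|^2\le2\E(v(0))\le\|v(0)\|^2$, and \eqref{amp} follows. In particular $v$ and $\partial_tv$ are bounded in every $H^k$ for $t\ge1$.

The functions $\|a''\|$, $W^{1/2}$ and $\|V'-\frac R2J\|$ of $t$ are therefore Lipschitz on $[1,\infty)$. They are square integrable by \eqref{int}, so they tend to zero. It follows that
\[
\|a'\|^2\le\|a-1\|\,\|a''\|\to0,\qquad \|J\|\le\|a\|_{L^\infty}\|c'\|\le\|a\|_{L^\infty}\|a'\|\to0 .
\]
Thus $\|V'\|\to0$, and $\|\partial_xv\|\to0$ by \eqref{dx2}. By interpolation $\partial_xv\to0$ in $H^1$. The one-dimensional Sobolev inequalities in $y$ and in $x$ now give
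\[
\|v\|_{L^\infty}^2\le C\|v\|_{H^1}\|\partial_xv\|_{H^1}\to0 .
\]

Let $R<\sqrt2$. Then $\int_0^\infty\|\partial_xu\|^2dt<\infty$ by \eqref{dx} and \eqref{int}. We have $\|\partial_x\Psi\|\le\|\partial_xu_1\|$, so $\|\tau\|\le C\|\partial_xu\|$ for $t\ge1$. The energy estimate for the heat equation \eqref{eqV} gives, for $t\ge t_0\ge1$,
\[
\big\|V(t)-e^{(t-t_0)\partial_x^2}V(t_0)\big\|^2\le\frac{R^2}2\int_{t_0}^\infty\|\tau\|^2\,ds .
\]
Letting first $t\to\infty$ and then $t_0\to\infty$ shows that $\|V(t)\|\to0$. Hence $v_2=V+\partial_x\Psi\to0$ in $L^2$, and $\|v\|\to0$ by \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tor}]
We have $R^2<2+\frac1{28}<(10/7)^2$, so Proposition~\ref{p:main} applies. Poincar\'e's inequality in $x$ gives $\|h'\|\le\alpha^{-1}\|p\|$. Using $m-1=|d|$, $|h'|\le1$ and \eqref{P2}, we obtain
\begin{equation}\label{mh}
\|mh'\|\le\|h'\|+\|d\|\le(1+\alpha^{-1})S^{1/2}.
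\end{equation}
Therefore
\[
\Big(\fr{R^2}{2}-1\Big)\|mh'\|^2\le\frac{(1+\alpha)^2}{56}\,S\le\frac{(1+\alpha)^2}4\,\D,
\]
and \eqref{main} yields $-2\dot\E\ge\big(1-\frac14(1+\alpha)^2\big)\D$, where the factor is positive.

Since $V$ has mean zero, \eqref{E} and \eqref{high} give $\E\le C(\alpha)(\|\partial_xu\|^2+\D)$. By \eqref{dx} and \eqref{mh} this is at most $C(\alpha)\D$. Hence $\E(v(t))\le e^{-\gamma t}\E(v(0))$ for some $\gamma=\gamma(\alpha)\in(0,1)$. Both assertions now follow from \eqref{Ebounds} and \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:soft}]
Put $\varepsilon=R^2/2-1\le\frac1{49}$. Because $|h|\le1$, we have $\|h'\|^2=(h,p)\le(LS)^{1/2}$. The first inequality in \eqref{mh} then gives
\begin{equation}\label{mh2}
\|mh'\|^2\le2(LS)^{1/2}+2S .
\end{equation}
Thus $\varepsilon\|mh'\|^2\le98\varepsilon^2L+\frac5{98}S\le98\varepsilon^2L+\frac57\D$, and $-2\dot\E\ge\frac27\D-98\varepsilon^2L$. As $\E\ge0$, the upper time average of $\D$ is at most $343\varepsilon^2L$. By \eqref{mh2} and the Cauchy--Schwarz inequality, that of $\|mh'\|^2$ is at most $C\varepsilon L$. It remains to apply \eqref{dx}.
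\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounded steady states}\label{s:liou}

We finally allow perturbations of infinite energy on the cylinder. For each constant cross flow $V$ there is then the steady state
\begin{equation}\label{tilt}
u=\Big(\frac{\sin y-RV\cos y}{1+R^2V^2},\;V\Big),\qquad\text{that is,}\quad \Psi=\Psi_*(V):=\Re\frac{e^{\rmi y}}{1+\rmi RV}.
\end{equation}

\begin{theorem}\label{t:liou}
Let $0<R<\sqrt2$, and let $u$ be a steady solution of \eqref{ns} on the cylinder that is bounded together with all its derivatives and satisfies $[u_1]=0$. Then $u$ is one of the flows \eqref{tilt}.
\end{theorem}

The constant $\sqrt2$ cannot be increased, since steady states that depend periodically on $x$ bifurcate at $R_L(\alpha)$ \cite{Yu}.

\begin{proof}
\emph{An estimate in terms of residuals.} For any field of the form \eqref{dec}, let $G$ be the function $\Delta w+\cos y-R\,u\cdot\nabla w$ minus its mean over $y$. A steady state satisfies $G=0$ and, by \eqref{eqV}, $V'-R\tau=k$ for a constant $k$.

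If $u-U$ is regular, we differentiate the second line of \eqref{E} and use $K(d-a'')=r$. This gives
\[
\dot\E=-(V',V'-R\tau)+\big\langle\Psi-\Re(he^{\rmi y}),G\big\rangle .
\]
By \eqref{P2} and \eqref{high}, $\|\Psi-\Re(he^{\rmi y})\|^2\le C\D$. Since $R<\sqrt2$, Proposition~\ref{p:main} and Young's inequality yield
\begin{equation}\label{res}
\|\partial_xu\|^2\le C(R)\big(|(V',V'-R\tau)|+\|G\|^2\big).
\end{equation}
We apply \eqref{res} to two truncations of the given steady state. Constants below may depend on $R$ and $u$, but not on the truncation length $\ell\ge1$.

\medskip
\emph{A sharp truncation.} Let $\theta(x)$ equal $1$ for $|x|\le\ell$ and $0$ for $|x|\ge\ell+1$, with derivatives bounded uniformly in $\ell$. Set $V_\ell=\theta V$ and $\Psi_\ell=\cos y+\theta(\Psi-\cos y)$. On $[-\ell,\ell]$ the residual $G_\ell$ vanishes, and the contribution to $(V_\ell',V_\ell'-R\tau_\ell)$ is $k(V(\ell)-V(-\ell))$, which is bounded. The two transition intervals also contribute a bounded amount. Hence \eqref{res} shows that $\partial_xu\in L^2(\Omega)$.

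The field $\partial_xu$ solves the linearized steady equations, whose coefficients have bounded derivatives. Interior elliptic estimates therefore give $\partial_xu\in H^j$ for all $j$. In particular $V'$ and $\tau$ are in $L^2(\R)$, so $k=0$.

Next we write, for a general field \eqref{dec},
\begin{equation}\label{G}
G=\big(-\partial_y^4+RV\partial_y^3\big)Z+G_1,\qquad Z=\Psi-\Psi_*(V).
\end{equation}
Up to its mean over $y$, the remainder $G_1$ is a polynomial in $V$, $\Psi$ and their derivatives of order at most four, and each monomial contains a derivative in $x$. For the steady state, $G_1$ is thus in $L^2$. The operator in \eqref{G} multiplies $e^{\rmi ny}$ by a number of modulus at least $n^4$, and $[Z]=0$. So $G=0$ implies $\partial_y^jZ\in L^2$ for $0\le j\le4$.

\medskip
\emph{A slow truncation.} Now let $\theta(x)=\theta_0(x/\ell)$, where $\theta_0$ is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Set
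\[
V_\ell=\theta V,\qquad \Psi_\ell=\Psi_*(\theta V)+\theta Z .
\]
The corresponding field $u_\ell$ has uniformly bounded derivatives, and $u_\ell-U$ is regular. Both $G_\ell$ and $V_\ell'-R\tau_\ell$ vanish for $|x|\le\ell$. The derivatives of $\theta$ are $O(\ell^{-1/2})$ in $L^2$. By \eqref{G} we therefore have
\[
\|G_\ell\|+\|V_\ell'-R\tau_\ell\|\le C\Big(\ell^{-1/2}+\|\partial_xu\|_{H^3(|x|>\ell)}+\sum_{j=0}^4\|\partial_y^jZ\|_{L^2(|x|>\ell)}\Big),
\]
which tends to zero as $\ell\to\infty$. Since $\|V_\ell'\|$ is bounded, \eqref{res} gives $\|\partial_xu_\ell\|\to0$. But $u_\ell=u$ for $|x|\le\ell$, so $\partial_xu=0$. Then $V$ is constant and $G_1=0$, and \eqref{G} shows that $Z=0$.
\end{proof}

\end{document}
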